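\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mdframed}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\overline{\mathbb{N}}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\down}{\mathbin{\downarrow}}
\DeclareMathOperator{\val}{val}

\title{The Polynomial Hirsch Bound Fails For Support Changes On Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The polynomial Hirsch conjecture asserts that any two vertices of a polytope $\{\x\in\R^n:\x\ge 0,\ A\x=\mathbf b\}$ are joined by an edge path along which the support changes only polynomially many times in $n$. We prove that this becomes false when $A\x=\mathbf b$ is relaxed to $A\x\le \mathbf b$. Namely, we construct convex polytopes in the nonnegative orthant of $\R^n$ with two vertices between which every edge path changes the support $n^{\Omega(\sqrt{\log\log n})}$ times. Consequently, under every pivot rule, the simplex method may have to raise a variable from zero superpolynomially often in the number of variables. The argument of Kalai and Kleitman still gives an upper bound of $n^{O(\log n)}$ in this generality. We have no polynomial bound on the number of rows of $A$, so the conjecture itself remains open.
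\end{abstract}

\maketitle

\section{Introduction}

A polynomial pivot rule for the simplex method can exist only if graphs of polytopes have short paths. The polynomial Hirsch conjecture predicts that they do, in that the diameter of a polytope with $n$ facets is bounded by a polynomial in $n$. In its favor, Kalai and Kleitman \cite{KK} proved a bound of $n^{O(\log n)}$, which has since been refined \cite{Todd,LGY}, and Natura \cite{Natura} proved the analogous conjecture for circuit walks.

In the other direction, Santos \cite{Santos} disproved the original Hirsch conjecture, with examples whose diameter is still linear in $n$. Black and Xue \cite{BX} ruled out a polynomial bound for coherent monotone paths. Black and Steiner \cite{BS} proved that shortest monotone paths on simple polytopes are NP-hard to find, and asked whether finding any path of polynomial length is hard. As they point out, reductions based on the existence of short paths cannot show this if the conjecture is true. It is thus natural to ask whether convex geometry can force \emph{every} path to return to the same constraints superpolynomially often. We show that it can.

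Let $P\subseteq\R^n_{\ge0}$ be a polytope. The \textbf{support} of a point is the set of its nonzero coordinates. The \textbf{support distance} between two vertices of $P$ is the minimum, over all edge paths joining them, of the number of edges whose endpoints have different supports. The largest support distance is the \textbf{support diameter} of $P$. By passing to slack variables, every polytope with $n$ facets can be written as $\{\x\in\R^n:\x\ge0,\ A\x=\mathbf b\}$. In this form distinct vertices have distinct supports, so the support diameter is the usual diameter. The polynomial Hirsch conjecture is therefore the case of equality constraints in the following question.

\medskip
\begin{mdframed}[userdefinedwidth=0.95\linewidth,align=center]
\textsc{Polynomial Hirsch bound for support changes}

\noindent\textbf{Question:} Is the support diameter of every polytope $\{\x\in\R^n:\x\ge0,\ A\x\le\mathbf b\}$ bounded by a polynomial in $n$?
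\end{mdframed}
\medskip

Our main result is that the answer is no. All logarithms are in base $2$.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is a rational polytope in $\R^n_{\ge0}$ with support diameter at least $n^{\sqrt{\log\log n}/40}$.
\end{theorem}

The distant vertices in our construction are the minimizers and the maximizers of one coordinate. This yields the following statement, which applies in particular to the omniscient pivot rule considered in \cite{BS}.

\begin{cor}\label{cor:pivots}
For every sufficiently large $n$, there are a linear program $\max\{\mathbf c^\intercal\x:\x\ge0,\ A\x\le\mathbf b\}$ in $n$ variables and a starting vertex from which every sequence of pivots to an optimum contains at least $n^{\sqrt{\log\log n}/40}$ pivots that raise one of $x_1,\dots,x_n$ from zero to a positive value.
\end{cor}

Theorem~\ref{thm:main} falls short of disproving the polynomial Hirsch conjecture, because we do not bound the number of rows of $A$ by a polynomial. Nor do we claim that our polytopes are simple. However, adding rows cannot make the support diameter arbitrarily large, as it can the usual diameter. The proof of Kalai and Kleitman applies with only minor changes.

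\begin{prop}\label{prop:upper}
Every polytope in $\R^n_{\ge0}$ has support diameter at most $(2n+1)^{1+\log n}$.
\end{prop}

Thus the worst-case support diameter is superpolynomial and at most quasi-polynomial. In particular, a proof of the polynomial Hirsch conjecture must use more than the convexity of the set that is intersected with the orthant.

The closest earlier work concerns combinatorial abstractions of polytopes. Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss{} \cite{EHRR} introduced connected layer families, to which the Kalai--Kleitman bound extends, and constructed such families of length $\Omega(n^2/\log n)$. Whether their length is polynomially bounded was the subject of the Polymath 3 project; see the survey \cite{SantosSurvey}. The published lower bounds that we know of in this setting are at most quadratic, and they are not realized by polytopes. Our construction also gives layer families of superpolynomial length (Remark~\ref{rem:layers}), but convexity requires more. In a layer family, the zeros common to an early and a late vertex need only be zeros of some vertex in each intermediate layer. In a polytope, the segment between those two vertices must not be an edge, and this depends on their nonzero coordinates as well.

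Our proof has three steps. In Section~\ref{sec:schedules} we introduce \textbf{schedules}, which are layer families that also record the order of magnitude of each coordinate. Magnitudes of odd order shrink over time and those of even order grow, and this allows us to realize schedules by polytopes with no long edges. In Section~\ref{sec:relays} we describe a \textbf{relay} construction, in which four parts take turns in order to repeat a schedule $K$ times. It loses only a factor of $8$ in the fraction of coordinates that are forced to vanish at each time, but it makes the ground set exponentially larger. In Section~\ref{sec:forests} we nest many copies of the resulting schedule along a randomly labeled forest, so that the lengths multiply while the large ground set is paid for only once. Section~\ref{sec:upper} proves Proposition~\ref{prop:upper}.

Several ingredients have precedents. Phasing out one group of symbols while phasing in another appears in \cite{EHRR}. Building linear programs from orders of magnitude is the tropical method used by Allamigeon, Benchimol, Gaubert, and Joswig \cite{ABGJ}, and our odd and even levels resemble the priorities of a parity game. Iterating thresholds along a randomly labeled tree is in the spirit of Valiant's amplification argument \cite{Valiant}.

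\section{Schedules}\label{sec:schedules}

Let $\Omega$ be a finite set and let $\NN=\{0,1,2,\dots\}\cup\{\infty\}$. The \textbf{density} of a subset of $\Omega$ is its size divided by $|\Omega|$. For $\x\in\NN^\Omega$ and an integer $h\ge1$, define the \textbf{level set}
\[L_h(\x):=\{p\in\Omega:\x(p)<h\},\]
and let $Z(\x):=L_1(\x)$ be the zero set of $\x$. For $\sigma\subseteq\Omega$, let $\x^\sigma$ be obtained from $\x$ by setting the coordinates in $\sigma$ to zero. For an integer $a\ge0$, let $\x\down a$ have coordinates $\max(\x(p)-a,0)$. Note that $L_h(\x\down a)=L_{h+a}(\x)$ and $\x^\sigma\down a=(\x\down a)^\sigma$.

A nonempty set $C\subseteq\NN^\Omega$ is an \textbf{odd condition} of height $H$ if
\[\x\in C\ \text{ and }\ L_h(\y)\subseteq L_h(\x)\text{ for all odd }h\le H\quad\Longrightarrow\quad\y\in C.\]
\textbf{Even conditions} are defined in the same way using even $h$. Conditions of either kind are closed under increasing coordinates and contain every $\x$ with $\min\x\ge H$.

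A \textbf{schedule} on $\Omega$ of length $T$ and height $H$ consists of odd conditions $B_1\subseteq\dots\subseteq B_T$ and even conditions $F_1\supseteq\dots\supseteq F_T$, all of height $H$. We write $U_t:=B_t\cap F_t$. One may think of $B_t$ as the vectors born by time $t$ and of $F_t$ as those that have not yet died. The schedule is \textbf{separating} if for every $t\in[T]$ and $\x\in U_t$ there is a set $\sigma\subseteq\Omega$ such that $\x^\sigma\in U_t$, and such that no vector in any $U_{t'}$ with $t'\ne t$ vanishes on all of $\sigma$.

\begin{lem}\label{lem:realize}
Suppose there is a separating schedule of length $T$ on $\Omega$. Then there is a rational polytope $P\subseteq\R_{\ge0}^{3|\Omega|+1}$, whose last coordinate we call time, with the following properties.
\begin{itemize}
\item[(a)] The time ranges over $[1,T]$ on $P$, and it is an integer at every vertex.
\item[(b)] The times of adjacent vertices differ by at most $1$.
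\item[(c)] If two vertices $\mathbf u,\mathbf v$ have different times, then some coordinate is zero at $\mathbf u$ and positive at $\mathbf v$.
\end{itemize}
In particular, $P$ has support diameter at least $T-1$.
\end{lem}

\begin{proof}
Lowering all coordinates that exceed $H$ to $H$ does not affect membership in $U_t$. Hence the set $V_t$ of coordinatewise minimal elements of $U_t$ is a nonempty subset of $\{0,\dots,H\}^\Omega$, and every element of $U_t$ lies above an element of $V_t$. If $\x\in V_t$ and $\sigma$ is given by the separating property, then $\x^\sigma=\x$ by minimality. Therefore,
\begin{equation}\label{eq:separate}
Z(\x)\not\subseteq Z(\y)\qquad\text{for all }\x\in V_t,\ \y\in V_{t'},\ t\ne t'.
\end{equation}

Let $\lambda:=2T$, and define $\val_t(0):=0$ and $\val_t(h):=\lambda^{3Th+(-1)^ht}$ for $h\ge1$. For all $s,t\in[T]$,
\begin{equation}\label{eq:values}
\begin{aligned}
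\lambda\val_t(h-1)&\le\val_s(h)&&\text{if }h\ge1,\\
\lambda\val_t(h)&\le\val_s(h)&&\text{if $h$ is odd and $s<t$, or if $h$ is even and $s>t$.}
\end{aligned}
\end{equation}
We apply $\val_t$ to vectors coordinatewise. The \textbf{generators} are the points
\[\mathbf g_t(\x):=(\val_t(\x),\val_t(\x),\val_t(\x),t)\qquad(t\in[T],\ \x\in V_t).\]
Call the first $3|\Omega|$ coordinates spatial. Let $Q$ be the Minkowski sum of the convex hull of the generators and the cone spanned by the spatial unit vectors.

We claim that the times of any two generators in a face $\Phi$ of $Q$ with $\dim\Phi\le2$ differ by at most $1$. Suppose instead that $\mathbf g_s(\x),\mathbf g_{s'}(\y)\in\Phi$ and $s<t<s'$ for an integer $t$. Obtain $\x'$ from $\x$ by rounding every positive coordinate down to an odd number, and obtain $\y'$ from $\y$ by rounding every coordinate down to an even number. The first operation preserves the odd level sets and the second preserves the even ones, so $\x'\in B_s\subseteq B_t$ and $\y'\in F_{s'}\subseteq F_t$. Thus $\max(\x',\y')\in U_t$, and there is some $\z\in V_t$ with $\z\le\max(\x',\y')$. By \eqref{eq:values},
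\begin{equation}\label{eq:middle}
\val_t(\z)\le\frac1{2T}\max\big(\val_s(\x),\val_{s'}(\y)\big).
\end{equation}
Let $(\mathbf m,t)\in\Phi$ be the point of time $t$ on the segment from $\mathbf g_s(\x)$ to $\mathbf g_{s'}(\y)$. Both endpoints have weight at least $1/T$ in this point, so the spatial part of $\mathbf g_t(\z)$ is at most $\mathbf m/2$.

The face $\Phi$ is the set of minimizers on $Q$ of a linear function with spatial part $\mathbf c\ge0$. Every zero entry of $\mathbf c$ gives a unit vector that is a recession direction of $\Phi$, so there are at most two such entries. Comparing $(\mathbf m,t)$ with $\mathbf g_t(\z)$ gives $\mathbf c^\intercal\mathbf m\le\mathbf c^\intercal\mathbf m/2$. Hence $\mathbf m$ has at most two nonzero entries. Since its entries come in triples, $\mathbf m=0$. Then $\x=\y=0$, which contradicts \eqref{eq:separate} and proves the claim.

Choose an integer $\rho$ larger than the sum of the spatial coordinates of every generator, and let $P$ consist of the points of $Q$ at which this sum is at most $\rho$. Then $P$ is a rational polytope. Each of its vertices is a vertex of $Q$ or lies on an unbounded edge of $Q$, so it is a generator plus a nonnegative multiple of one spatial unit vector. This gives (a). Each edge of $P$ lies in a face of $Q$ of dimension at most $2$, so the claim gives (b). Finally, let $\mathbf u$ and $\mathbf v$ arise from generators $\mathbf g_t(\x)$ and $\mathbf g_{t'}(\y)$ with $t\ne t'$. By \eqref{eq:separate}, there is some $p\in Z(\x)\setminus Z(\y)$. At least two copies of the coordinate $p$ vanish at $\mathbf u$, and all three are positive at $\mathbf v$. This gives (c).
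\end{proof}

\begin{remark}\label{rem:layers}
The families $\{Z(\x):\x\in V_t\}$ for $t\in[T]$ are pairwise disjoint by \eqref{eq:separate}. The derivation of \eqref{eq:middle} shows that the intersection of two sets from different families is contained in a set from each family in between. These are the non-pure layer families of Polymath 3 \cite{SantosSurvey}.
\end{remark}

\section{Relays}\label{sec:relays}

It remains to construct separating schedules that are much longer than their ground sets. As an intermediate step, we ignore the size of the ground set and only keep track of densities.

A \textbf{$(\mu,\varphi,\varepsilon)$-block} is a schedule of some length $T$ and even height $H\ge2$, together with \textbf{regions} $R_1,\dots,R_T\subseteq\Omega$ of density exactly $\mu$, such that the following hold for all $t\in[T]$ and $\x\in U_t$.
\begin{itemize}
\item[(B1)] The set $Z(\x)$ has density at most $\mu$.
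\item[(B2)] There is a set $\sigma\subseteq R_t$ with $|\sigma|\ge\varphi|R_t|$ and $\x^\sigma\in U_t$.
\item[(B3)] For all $t'\ne t$, we have $|Z(\x)\cap R_{t'}|\le\varepsilon|R_{t'}|$.
\end{itemize}
Disjoint regions would limit the length to $1/\mu$. Our goal is a length that is superpolynomial in $1/(\varphi\mu)$, with $\varepsilon$ small compared to $\varphi$.

Fix a $(\mu,\varphi,\varepsilon)$-block on $\Omega$ and an integer $K\ge2$ with $K\mu\le1/4$. A \textbf{part} is a copy of $\Omega^K$, on which we will run the block once in each of the $K$ coordinate directions. A part is either \textbf{falling} or \textbf{rising}, and we use the following notation for the two kinds.
\[
\begin{array}{c|cccc}
&M_t&S_t&\theta_k&\kappa\\\hline
\text{falling}&F_t&B_t&kH&1\\
\text{rising}&B_t&F_t&kH+1&2
\end{array}
\]
Let $k\in[K]$, and write the points of a part as $(\xi,p,\eta)\in\Omega^{k-1}\times\Omega\times\Omega^{K-k}$. The points with a given $\eta$ form a \textbf{$k$-fiber}. For a vector $\x$ on the part, the \textbf{profile} of this fiber is the vector $\x_\eta\in\NN^\Omega$ given by
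\[\x_\eta(p):=\min_\xi\x(\xi,p,\eta),\qquad\text{and we set}\qquad\widehat\x_\eta:=\x_\eta\down kH.\]
The fiber is \textbf{thin} if for every $p\in\Omega$, at most a $\mu$-fraction of all $\xi$ satisfy $\x(\xi,p,\eta)<\kappa$. We say that \textbf{most} $k$-fibers have a property if the fraction of those that do not is at most $(K-k)\mu$. For $t\in[T]$, we say that at $(k,t)$ the vector $\x$ is
\begin{itemize}
\item \textbf{tame} if for most $k$-fibers, $\widehat\x_\eta\in M_t$ and $L_{\theta_k}(\x_\eta)$ has density at most $\mu$;
\item \textbf{sparse} if for every $k$-fiber that is not thin, $\widehat\x_\eta\in S_t$ and $L_\kappa(\x_\eta)$ has density at most $\mu$;
\item \textbf{ready} if for most $k$-fibers, $\widehat\x_\eta\in S_t$;
\item \textbf{idle} if for most $k$-fibers, $\min\x_\eta\ge\theta_{k+1}$.
\end{itemize}
Being idle does not depend on $t$. Since $kH$ is even and the level sets of a profile are projections of level sets of $\x$, being tame or idle is an even condition on a falling part, and being sparse or ready is an odd one. On a rising part the parities are exchanged. All these conditions have height $(K+2)H$. Finally, let $R_{k,t}:=\Omega^{k-1}\times R_t\times\Omega^{K-k}$.

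\begin{lem}\label{lem:part}
The following hold for a vector $\x$ on a part of either kind.
\begin{itemize}
\item[(a)] If $\x$ is idle at $k$, then it is tame and ready at $(k,t)$ for every $t$.
\item[(b)] If $k<K$ and $\x$ is tame at $(k+1,t)$, then it is idle at $k$.
\item[(c)] If $\x$ is sparse at $(k,t)$, then $L_\kappa(\x)$ has density at most $\mu$ in every $k$-fiber. If moreover $k<K$, then $\x$ is sparse at $(k+1,t')$ for every $t'$.
\item[(d)] If $\x$ is tame, sparse, and ready at $(k,t)$, then so is $\x^\sigma$ for some $\sigma\subseteq R_{k,t}$ with $|\sigma|\ge\frac\varphi2|R_{k,t}|$.
\item[(e)] If $\x$ is tame and sparse at $(k,t)$, then $|Z(\x)\cap R_{k',t'}|\le(\varepsilon+K\mu)|R_{k',t'}|$ for all $(k',t')\ne(k,t)$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), if $\min\x_\eta\ge\theta_{k+1}$, then $L_{\theta_k}(\x_\eta)$ is empty. Also $\min\widehat\x_\eta\ge H$, so $\widehat\x_\eta\in M_t\cap S_t$.

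For (b), index the $k$-fibers by pairs $\eta=(p,\eta')$, where $\eta'$ indexes a $(k+1)$-fiber. Then $\min\x_\eta=\x_{\eta'}(p)$, so $\min\x_\eta<\theta_{k+1}$ holds exactly when $p\in L_{\theta_{k+1}}(\x_{\eta'})$. By tameness, the fraction of such pairs is at most $(K-k-1)\mu+\mu=(K-k)\mu$.

For (c), the density bound follows by averaging over $p$ in a thin fiber. In any other fiber it holds because $(\xi,p,\eta)\in L_\kappa(\x)$ implies $p\in L_\kappa(\x_\eta)$. This bound for all $k$-fibers says precisely that all $(k+1)$-fibers are thin.

For (d), call a $k$-fiber \emph{usable} if $\widehat\x_\eta\in M_t\cap S_t=U_t$. Since $\x$ is tame and ready, the fraction of usable fibers is at least $1-2K\mu\ge1/2$. For each usable fiber, apply (B2) to $\widehat\x_\eta$ to obtain $\sigma_\eta\subseteq R_t$. Let $\sigma$ be the union of the sets $\Omega^{k-1}\times\sigma_\eta\times\{\eta\}$, which has the required size, and let $\y:=\x^\sigma$. On fibers that are not usable, $\y$ agrees with $\x$. On a usable fiber, $\widehat\y_\eta=(\widehat\x_\eta)^{\sigma_\eta}\in U_t$, so $L_{kH+1}(\y_\eta)=Z(\widehat\y_\eta)$ has density at most $\mu$ by (B1). As $\kappa$ and $\theta_k$ are at most $kH+1$, this fiber meets the requirements in the definitions of tame, sparse, and ready.

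For (e), suppose first that $k'<k$. By tameness, the set $\{(\xi,p,\eta):p\in L_{\theta_k}(\x_\eta)\}$ has density at most $(K-k)\mu+\mu\le K\mu$, and it contains $Z(\x)$. Membership in this set does not depend on $\xi$, while membership in $R_{k',t'}$ depends only on $\xi$. Hence $Z(\x)$ covers at most a $K\mu$-fraction of $R_{k',t'}$. If $k'>k$, then $R_{k',t'}$ is a union of $k$-fibers, and the fraction is at most $\mu$ by (c).

Suppose finally that $k'=k$ and $t'\ne t$. All $k$-fibers meet $R_{k,t'}$ in sets of the same size. At most a $(K-1)\mu$-fraction of the fibers have $\widehat\x_\eta\notin M_t$. In a thin fiber, $Z(\x)$ covers at most a $\mu$-fraction of the points of $R_{k,t'}$. Every remaining fiber has $\widehat\x_\eta\in U_t$ by sparseness. There $(\xi,p,\eta)\in Z(\x)$ implies $p\in Z(\widehat\x_\eta)$, so the fraction is at most $\varepsilon$ by (B3). In total, the fraction is at most $(K-1)\mu+\mu+\varepsilon$.
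\end{proof}

A single part need not be ready, so we cannot always apply Lemma~\ref{lem:part}(d) to it. We therefore arrange four parts in a cycle, in such a way that one of them is always available.

\begin{lem}\label{lem:relay}
Suppose there is a $(\mu,\varphi,\varepsilon)$-block of length $T$ on $m$ elements, and let $K\ge2$ satisfy $K\mu\le1/4$. Then there is a $(\mu,\varphi/8,\varepsilon+K\mu)$-block of length $KT$ on $4m^K$ elements.
\end{lem}

\begin{proof}
The new ground set is the disjoint union of four parts indexed by $\mathbb Z/4\mathbb Z$, where parts $0$ and $2$ are falling and parts $1$ and $3$ are rising. The new times are the pairs $(g,t)\in[K]\times[T]$ in lexicographic order. At time $(g,t)$, we evaluate the falling parts at $(g,t)$ and the rising parts at $(K+1-g,t)$. The new region is the union of the four corresponding sets $R_{k,t}$, and it has density $\mu$. For each $i$, consider the following requirements on a vector.
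\begin{itemize}
\item[(R1)] Part $i$ is tame.
\item[(R2)] Part $i$ is idle or part $i+1$ is ready.
\item[(R3)] Part $i$ is idle or part $i+2$ is idle.
\item[(R4)] Part $i+1$ is sparse.
\end{itemize}
Let $F'_{(g,t)}$ be defined by these requirements for $i\in\{0,2\}$, and let $B'_{(g,t)}$ be defined by them for $i\in\{1,3\}$. The former is an even condition and the latter is an odd condition, both of height $(K+2)H$.

We first check that this is a schedule. For fixed $g$, the required inclusions follow from those for $F_t$ and $B_t$. Now let $\x\in F'_{(g+1,t)}$. By Lemma~\ref{lem:part}(b), both falling parts are idle at $g$. Together with Lemma~\ref{lem:part}(a), this gives (R1)--(R3) for $i\in\{0,2\}$ at every time $(g,t')$. The rising parts are sparse at $(K-g,t)$, and hence at $(K+1-g,t')$ by Lemma~\ref{lem:part}(c). Thus $F'_{(g+1,t)}\subseteq F'_{(g,t')}$. Exchanging the roles of the two kinds of parts gives $B'_{(g,t)}\subseteq B'_{(g+1,t')}$.

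Next, let $\x\in B'_{(g,t)}\cap F'_{(g,t)}$. All four parts are tame and sparse, so (B1) and (B3) follow from Lemma~\ref{lem:part}(c) and (e). For (B2), we claim that there is some $i$ such that parts $i$ and $i+1$ are ready and part $i+2$ is idle. By (R3), some falling part and some rising part are idle. They are consecutive on the cycle, say parts $\ell+2$ and $\ell+3$, and both are ready by Lemma~\ref{lem:part}(a). If part $\ell+1$ is ready, take $i=\ell+1$. Otherwise part $\ell$ is idle by (R2), and we take $i=\ell+2$.

Apply Lemma~\ref{lem:part}(d) to part $i$. The resulting set $\sigma$ covers at least a $\varphi/8$-fraction of the new region. In $\x^\sigma$, part $i$ is still tame, sparse, and ready, and the other parts are unchanged. Part $i$ may have stopped being idle. This violates no requirement, because part $i+1$ is ready and part $i+2$ is idle. Hence $\x^\sigma\in B'_{(g,t)}\cap F'_{(g,t)}$.
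\end{proof}

The density $\mu$ does not change in Lemma~\ref{lem:relay}, so we may iterate with the same $K$.

\begin{cor}\label{cor:block}
Let $j\ge1$, $T=2^{j^2}$, $q=24j\cdot16^j$, and $\varphi=8^{-j}$. Then there is a $(1/q,\varphi,\varphi/24)$-block of length $T$ on $m$ elements, where $q\le m\le(4q)^T$.
\end{cor}

\begin{proof}
On $[q]$, the choices $R_1=\{1\}$, $B_1=\{\x:Z(\x)\subseteq\{1\}\}$, and $F_1=\NN^{[q]}$ give a $(1/q,1,0)$-block of length $1$ and height $2$. Apply Lemma~\ref{lem:relay} $j$ times with $K=2^j$, noting that $K/q\le1/4$. The length becomes $K^j=T$, and the third parameter becomes $jK/q=\varphi/24$. The sizes of the ground sets satisfy $4m_{i+1}=16m_i^K\le(4m_i)^K$, which gives the bound on $m$.
\end{proof}

\section{Forests}\label{sec:forests}

We now nest $b$ copies of a block. The elements of the block serve only as labels on a forest. The degree of the forest depends on the densities and on $\log T$, and the size of the block affects only the number of trees.

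Fix a $(\mu,\varphi,\varphi/24)$-block of length $T$ and height $H$ on a set $\mathcal A$ of size $m$. Let $b,r,D,w$ be positive integers with
\begin{equation}\label{eq:parameters}
r\ge6+\log T,\qquad D=\frac{4r}{\varphi\mu},\qquad w>b(2m+\log T).
\end{equation}
Consider $w$ disjoint complete $D$-ary trees of depth $b$. We say that the leaves have \textbf{rank} $0$, their parents have rank $1$, and so on up to the roots, which have rank $b$. Every node other than a root will receive a label from $\mathcal A$.

A \textbf{plan} is a sequence of triples $(t_k,\sigma_k,C_k)$ for $k\in[b]$, where $t_k\in[T]$, $\sigma_k\subseteq R_{t_k}$, and $C_k\subseteq\mathcal A$ satisfy
\[|\sigma_k|\ge\varphi\mu m\qquad\text{and}\qquad|C_k\cap R_t|\le\varphi\mu m/24\quad\text{for all }t\ne t_k.\]
Given a labeling and a plan, we define \textbf{good} nodes recursively. Every leaf is good. A node of rank $k\ge1$ is good if
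\begin{itemize}
\item[(G1)] at least $r$ of its children are good and have a label in $\sigma_k$, and
\item[(G2)] for each $t\ne t_k$, fewer than $r$ of its children have a label in $C_k\cap R_t$.
\end{itemize}

\begin{lem}\label{lem:labels}
There is a labeling for which every plan has a good root.
\end{lem}

\begin{proof}
Choose the labels independently and uniformly, and fix a plan. We show by induction on the rank that every node is good with probability at least $1/2$. Consider a node of rank $k\ge1$. Whether a child is good depends only on the labels of its proper descendants. Thus the events that a child is good and has a label in $\sigma_k$ are independent, and each has probability at least $\varphi\mu/2$. The expected number of such children is at least $2r$, so by the Chernoff bound (G1) fails with probability at most $e^{-r/4}<1/4$. The probability that (G2) fails is at most
\[T\binom Dr\Big(\frac{\varphi\mu}{24}\Big)^r\le T\Big(\frac{eD\varphi\mu}{24r}\Big)^r=T\Big(\frac e6\Big)^r\le T2^{-r}<\frac14.\]
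This completes the induction. The trees are independent, so the plan has no good root with probability at most $2^{-w}$. There are at most $(T4^m)^b<2^w$ plans, and the lemma follows from the union bound.
\end{proof}

\begin{lem}\label{lem:forest}
There is a separating schedule of length $T^b$ on $wD^b$ elements.
\end{lem}

\begin{proof}
Fix a labeling from Lemma~\ref{lem:labels}, and let $\Omega$ be the set of leaves. For $\x\in\NN^\Omega$ and a word $\pi\in[T]^k$ with $k\le b$, we define a vector $\x_\pi$ on the nodes of rank $k$. For the empty word it is $\x$. For $t\in[T]$, let $\x_{\pi t}(v)$ be the $r$th smallest value of $\x_\pi$ among the children of $v$ with a label in $R_t$, or $\infty$ if there are fewer than $r$ such children. For $k<b$, we also define $\overline\x_\pi\in\NN^{\mathcal A}$ by letting $\overline\x_\pi(a)$ be the minimum of $\x_\pi$ over the nodes of rank $k$ labeled $a$, or $\infty$ if there are none. The sets $L_h(\x_\pi)$ and $L_h(\overline\x_\pi)$ are monotone functions of $L_h(\x)$.

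The times are the words $\tau=t_1\cdots t_b\in[T]^b$ in lexicographic order, and we write $\tau_{<k}:=t_1\cdots t_{k-1}$. Let $s_k:=(b-k)(H+2)+2$, which is even. Define $B^*_\tau$ to be the set of all $\x$ such that for every $k\in[b]$,
\begin{equation}\label{eq:born}
\overline\x_{\tau_{<k}}\down s_k\in B_{t_k}\qquad\text{and}\qquad\min\x_{\tau_{<k}t}\ge s_k-1\ \text{ for all }t>t_k.
\end{equation}
Define $F^*_\tau$ to be the set of all $\x$ such that for every $k\in[b]$,
\begin{equation}\label{eq:alive}
\overline\x_{\tau_{<k}}\down s_k\in F_{t_k}\qquad\text{and}\qquad\min\x_{\tau_{<k}t}\ge s_k\ \text{ for all }t<t_k.
\end{equation}
These are an odd and an even condition, respectively, of height $s_1+H$. Let $U^*_\tau:=B^*_\tau\cap F^*_\tau$.

We first check that this is a schedule. Let $\tau<\tau'$ first differ at position $k$, and let $\x\in B^*_\tau$. Then \eqref{eq:born} holds for $\tau'$ at all positions up to $k$, since $t_k<t'_k$. Moreover, $\min\x_{\tau_{<k}t'_k}\ge s_k-1$. Every vector appearing in \eqref{eq:born} for $\tau'$ at a position $k'>k$ is derived from this one. Its entries before shifting are therefore at least $s_k-1>s_{k'}+H$, so the remaining requirements hold as well. Thus $B^*_\tau\subseteq B^*_{\tau'}$. The same argument using \eqref{eq:alive} gives $F^*_{\tau'}\subseteq F^*_\tau$.

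To see that the schedule is separating, let $\x\in U^*_\tau$. For each $k$, the vector $\z_k:=\overline\x_{\tau_{<k}}\down s_k$ lies in $U_{t_k}$. Apply (B2) to it to obtain $\sigma_k$, and let $C_k:=Z(\z_k^{\sigma_k})$. By (B3), the triples $(t_k,\sigma_k,C_k)$ form a plan. Starting at a good root and repeatedly using (G1), we find a complete $r$-ary subtree $W$ of depth $b$, all of whose nodes are good, and whose nodes of rank $k-1$ have labels in $\sigma_k$. Let $\sigma$ be the set of leaves of $W$, and let $\y:=\x^\sigma$.

We claim that $\y\in U^*_\tau$. A node outside $W$ has no descendant in $\sigma$, so $\y_\pi$ and $\x_\pi$ agree outside $W$ for every word $\pi$. In particular, $\overline\y_{\tau_{<k}}$ and $\overline\x_{\tau_{<k}}$ agree outside $\sigma_k$. Hence
\begin{equation}\label{eq:dominate}
\overline\y_{\tau_{<k}}\down s_k\ \ge\ \z_k^{\sigma_k}\in U_{t_k},
\end{equation}
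which gives the first requirements in \eqref{eq:born} and \eqref{eq:alive}. The second requirements need only be checked at nodes $v\in W$ of rank $k$. By \eqref{eq:dominate}, every child $u$ of $v$ with $\y_{\tau_{<k}}(u)\le s_k$ has its label in $C_k$. For $t\ne t_k$, property (G2) says that fewer than $r$ of these children have a label in $R_t$. Thus $\y_{\tau_{<k}t}(v)>s_k$, which proves the claim.

Finally, let $\z$ be any vector that vanishes on $\sigma$. Since $\sigma_k\subseteq R_{t_k}$, induction on $k$ shows that $\z_{t_1\cdots t_k}$ vanishes on the nodes of $W$ of rank $k$. If $\tau'\ne\tau$ first differs from $\tau$ at position $k$, then membership in $U^*_{\tau'}$ would require $\min\z_{t_1\cdots t_k}\ge s_k-1\ge1$. Hence $\z\notin U^*_{\tau'}$.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:pivots}]
Let $n$ be sufficiently large, and set
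\[j:=\Big\lfloor\tfrac12\sqrt{\log\log n}\Big\rfloor,\qquad b:=\Big\lfloor\frac{\log n}{14j}\Big\rfloor.\]
Take the block from Corollary~\ref{cor:block}. Its length satisfies $T=2^{j^2}\le(\log n)^{1/4}\le b$. The integers
\[r:=j^2+6,\qquad D:=4r\cdot8^jq=96j(j^2+6)2^{7j},\qquad w:=3bm\]
satisfy \eqref{eq:parameters}, since $\log T=j^2<m$. For large $j$, we have $D\le2^{8j}$ and $m\le(4q)^T\le2^{5jb}$. By Lemmas~\ref{lem:forest} and~\ref{lem:realize}, we obtain a polytope on which the time ranges over $[1,T^b]$ and whose number of coordinates is
\[3wD^b+1\le9b\cdot2^{13jb}+1\le2^{14jb}\le n.\]
We add zero coordinates to place it in $\R^n_{\ge0}$. By Lemma~\ref{lem:realize}, every edge path from a vertex of minimum time to one of maximum time contains at least $T^b-1$ edges along which a zero coordinate becomes positive. For large $n$,
\[T^b-1=2^{j^2b}-1\ge n^{j/15}-1\ge n^{\sqrt{\log\log n}/40}.\]
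This proves the theorem. For the corollary, maximize the time starting from a vertex of time $1$, and recall that every pivot either stays at the current vertex or traverses an edge.
\end{proof}

\section{Upper Bound}\label{sec:upper}

The following is the argument of Kalai and Kleitman \cite{KK}, in the layered form of \cite{EHRR}. We include it to verify that it is unaffected by the constraints that we do not count.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix a vertex of $P\subseteq\R^n_{\ge0}$, and partition the vertices into layers according to their support distance from it. For $Z\subseteq[n]$, let $P_Z$ be the face on which the coordinates in $Z$ vanish. Its graph is connected, so the layers that it meets form an interval. For an interval $I$ of layers, all met by $P_Z$, let $N(Z,I)$ be the set of $i\notin Z$ such that $P_{Z\cup\{i\}}$ meets a layer in $I$. Let $f(k)$ be the maximum of $|I|$ over all such pairs with $|N(Z,I)|\le k$.

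We have $f(0)\le1$. Otherwise, some edge of $P_Z$ would join two consecutive layers of $I$, although both of its endpoints have zero set exactly $Z$.

Now let $|N(Z,I)|\le k$ with $k\ge1$. Let $I_1$ and $I_2$ be the longest initial and final segments of $I$, possibly empty, with $|N(Z,I_1)|\le k/2$ and $|N(Z,I_2)|\le k/2$. Suppose that $I_0:=I\setminus(I_1\cup I_2)$ is nonempty. Extending $I_1$ and $I_2$ by one layer each gives two subsets of $N(Z,I)$ of size greater than $k/2$, which share some $i$. Then $P_{Z\cup\{i\}}$ meets every layer in $I_0$, so $|I_0|\le f(k-1)$. Thus
\[f(k)\le f(k-1)+2f(\lfloor k/2\rfloor).\]
Iterating gives $f(k)\le(2k+1)f(\lfloor k/2\rfloor)$. Hence there are at most $f(n)\le(2n+1)^{1+\log n}$ layers.
\end{proof}

\section{Conclusion}

The main question left open is whether the number of additional inequalities can be made polynomial, which would disprove the polynomial Hirsch conjecture. Our construction reuses the sign constraints many times, but it places no limit on the other facets of the convex hull in Lemma~\ref{lem:realize}. Passing to a small extended formulation would not suffice by itself, since edges of an extension may project to long chords.

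A natural intermediate question is whether Theorem~\ref{thm:main} holds for simple polytopes on which the sign constraints define distinct facets. A generic perturbation does not show this, as it may split a vertex into vertices at which few sign constraints are tight. Finally, we leave open the precise growth of the worst-case support diameter between the bounds of Theorem~\ref{thm:main} and Proposition~\ref{prop:upper}.

\begin{thebibliography}{99}

\bibitem{ABGJ} X.~Allamigeon, P.~Benchimol, S.~Gaubert, and M.~Joswig, \emph{Log-barrier interior point methods are not strongly polynomial}, SIAM J. Appl. Algebra Geom. \textbf{2} (2018), 140--178.

\bibitem{BS} A.~E. Black and R.~Steiner, \emph{Finding short paths on simple polytopes}, arXiv:2603.05482, 2026.

\bibitem{BX} A.~E. Black and L.~Xue, \emph{Any proof of polynomial Hirsch must be completely incoherent}, arXiv:2607.11628, 2026.

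\bibitem{EHRR} F.~Eisenbrand, N.~H\"ahnle, A.~Razborov, and T.~Rothvo\ss, \emph{Diameter of polyhedra: limits of abstraction}, Math. Oper. Res. \textbf{35} (2010), 786--794.

\bibitem{KK} G.~Kalai and D.~J. Kleitman, \emph{A quasi-polynomial bound for the diameter of graphs of polyhedra}, Bull. Amer. Math. Soc. \textbf{26} (1992), 315--316.

\bibitem{LGY} T.~Liu, D.~Ge, and Y.~Ye, \emph{A curved-path refinement of the Kalai--Kleitman diameter bound}, arXiv:2609.33434, 2026.

\bibitem{Natura} B.~Natura, \emph{Circuit diameter of polyhedra is strongly polynomial}, arXiv:2602.06958, 2026.

\bibitem{Santos} F.~Santos, \emph{A counterexample to the Hirsch conjecture}, Ann. of Math. \textbf{176} (2012), 383--412.

\bibitem{SantosSurvey} F.~Santos, \emph{Recent progress on the combinatorial diameter of polytopes and simplicial complexes}, TOP \textbf{21} (2013), 426--460.

\bibitem{Todd} M.~J. Todd, \emph{An improved Kalai--Kleitman bound for the diameter of a polyhedron}, SIAM J. Discrete Math. \textbf{28} (2014), 1944--1947.

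\bibitem{Valiant} L.~G. Valiant, \emph{Short monotone formulae for the majority function}, J. Algorithms \textbf{5} (1984), 363--366.

\end{thebibliography}

\end{document}
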